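# Semi-Streaming Lower Bounds for Hypergraph Matching: Greedy Is Asymptotically Optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study maximum matching in $k$-uniform hypergraphs, also known as $k$-set packing, in the one-pass semi-streaming model. The greedy algorithm is a $k$-approximation. We prove that, for every $\varepsilon>0$ and every sufficiently large fixed $k$, a $(1-\varepsilon)k$-approximation requires $n^{1+\Omega(1/\log\log n)}$ bits of memory on $n$ vertices. This holds for $k$-partite hypergraphs, and for randomized algorithms with unlimited running time.

It follows that the best semi-streaming ratio is also $(1\pm o(1))k$ for weighted and submodular hypergraph matching, and for the unweighted intersection of $k$ matroids.

## 1 Introduction

Let $G=(V,E)$ be a $k$-uniform hypergraph with $n$ vertices. A *matching* is a set of pairwise disjoint edges, and $\nu(G)$ denotes the largest size of a matching. A matching $M\subseteq E$ is an *$\alpha$-approximation* if $\alpha|M|\ge\nu(G)$. The hypergraph is *$k$-partite* if $V$ is divided into $k$ parts and every edge has one vertex in each part. Maximum matching in this case is the $k$-dimensional matching problem.

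Every maximal matching is a $k$-approximation. Offline one can do better by a constant factor: for fixed $k\ge 3$, local search achieves $(k+1)/3+\varepsilon$ in polynomial time [3].

In the semi-streaming model [4], the edges arrive one by one in an adversarial order. The algorithm reads them once, keeps $n\operatorname{polylog} n$ bits, and finally outputs a matching. Throughout, $k$ is fixed and $n$ tends to infinity. The greedy algorithm maintains a maximal matching, so the ratio $k$ is attainable. Since running time is not restricted in this model, offline hardness results give no lower bound. We ask whether the greedy ratio can be improved by a constant factor for large $k$, as it can offline.

### 1.1 Our Contribution

For graphs, a sequence of lower bounds [7, 10, 11, 1] led to the theorem of Assadi, Jiang and Xiang [2] that the ratio $2$ is optimal. Their bound carries over to every $k\ge2$ by duplicating vertices. We know of no larger published bound for fixed $k$ in this model.

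Two lower bounds that grow with $k$ are due to Feldman, Norouzi-Fard, Svensson and Zenklusen [5], who consider $k$ partition matroids.

- For $\alpha\le k/(32\ln k)$, an $\alpha$-approximation needs memory $\Omega(e^{k/(8\alpha)}/k^2)$. This is a constant when $k$ is fixed.
- The ratio $k-\varepsilon$ needs large memory if the constraints are accessible only through a common independence oracle. That model hides the vertices of an edge from the algorithm.

We determine the ratio asymptotically, including its leading constant.

**Theorem 1.** *For every $\varepsilon\in(0,1)$ and every sufficiently large $k$, there is $\beta>0$ with the following property. For every large $n$, there is a distribution on streams of $k$-partite $k$-uniform hypergraphs with $n$ vertices on which any randomized one-pass algorithm using at most $n^{1+\beta/\log\log n}$ bits outputs a $(1-\varepsilon)k$-approximation with probability $o(1)$ as $n\to\infty$.*

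We prove this theorem in Section 4. It does not determine the lower-order term of the ratio, or the exact ratio for any particular $k\ge3$.

**Extension: weights, submodular functions and matroids.** In weighted matching the objective is a sum of non-negative edge weights. In submodular matching it is a non-negative submodular function of the chosen edges, given by a value oracle. We assume that the largest and the smallest positive marginal values differ by a factor polynomial in $n$. In $k$-matroid intersection we seek a largest set independent in $k$ given matroids. There the memory must be near-linear in the size of that set, up to logarithmic factors in the length of the stream.

**Theorem 2.** *As $k\to\infty$, the best ratio of a one-pass semi-streaming algorithm is $(1\pm o(1))k$ for each of the following problems:*

1. *maximum cardinality and maximum weight matching in $k$-uniform hypergraphs;*
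2. *monotone and non-monotone submodular matching in $k$-uniform hypergraphs;*
3. *unweighted $k$-matroid intersection, with a separate oracle for each matroid.*

The upper bounds are known, and we recall them in Section 4.

### 1.2 Our Technique

Our building block is a *gadget*. In each of $T$ steps it offers $b$ sets, and a secret declares one of them correct. The correct sets are pairwise disjoint, while the wrong sets pairwise intersect. Hidden choices of this kind underlie the bounds of [5] and, for $b=2$, the online lower bound of Tröbst and Udwani [14]. We need a gadget in which $b$ is an arbitrarily large constant and the sets have only $(1+o(1))T$ vertices. We build it in Section 2 by repeated use of the Pippenger–Spencer theorem.

A gadget has constant size, so a streaming algorithm can store all of it. We therefore form each edge as a union of sets from several gadgets, arranged in levels, and hide which sets go together. For the hiding we adapt the blueprint method of [1]. That method builds on the Ruzsa–Szemerédi graphs of Fischer et al. [6], the random edge deletions of Goel, Kapralov and Khanna [7], and the multi-phase constructions of Kapralov [10, 11]. We prove everything that we need from it. Its effect is that the algorithm can only retain edges whose gadgets have matching secrets, whereas the optimum combines gadgets with different secrets.

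We charge a retained edge to the first level at which it uses a wrong set. Each copy of a gadget is then charged at most once, although the optimum uses it $T$ times. The fraction of copies that can be charged decreases geometrically with the level. Hence almost all of the $k$ vertices of an edge can be spent on the first level, and this gives the leading constant $1$.

## 2 Gadgets

We write $[T]=\{1,\dots,T\}$. Logarithms are in base $2$.

**Definition 3.** A *$(T,b,\kappa)$-gadget* has a finite vertex set divided into $\kappa$ parts. For each *secret* $s\in\mathbb Z_b^T$, *step* $t\in[T]$ and *option* $c\in\mathbb Z_b$, it specifies a *pattern* $P_s(t,c)$, which is a set with one vertex in each part. The pattern is *correct* if $c=s_t$, and *wrong* otherwise. We require the following.

- **(G1)** $P_s(t,c)$ depends on $s$ only through $s_1,\dots,s_{t-1}$.
- **(G2)** For each $s$, the $T$ correct patterns are pairwise disjoint.
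- **(G3)** For each $s$, any two wrong patterns intersect.

It suffices to construct patterns with *at most* one vertex in each part. Indeed, we can add to each part a private vertex for every pair $(t,c)$, and use it whenever $P_s(t,c)$ misses that part. The same padding lets us increase $\kappa$.

The *trivial gadget* consists of a single vertex and has parameters $(1,1,1)$. The next gadget is a variant of the two-choice construction of [14].

**Lemma 4.** *For every $T\ge1$ there is a $(T,2,T)$-gadget.*

*Proof.* For $1\le t<t'\le T$ and $c\in\mathbb Z_2$, create a vertex $(t,c,t')$ in part $t+t'\bmod T$. Let
$$P_s(t,c)=\{(t,c,t'):t'>t\}\ \cup\ \{(t'',1-s_{t''},t):t''<t\}.$$
The vertices of this set lie in distinct parts, and (G1) holds. A vertex $(t,c,t')$ belongs to exactly one correct pattern: that of step $t$ if $c=s_t$, and that of step $t'$ otherwise. This gives (G2). Each step has one wrong pattern, and those of steps $t<t'$ share the vertex $(t,1-s_t,t')$. After padding, (G3) holds. ∎

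The rest of this section treats large $b$. We use the edge-colouring theorem of Pippenger and Spencer [13]. The form below, which assumes no regularity, is a special case of Kahn's theorem [9].

**Proposition 5** ([13, 9]). *Fix $m\ge2$. Consider an $m$-uniform hypergraph of maximum degree at most $D$ in which any two edges share at most one vertex. Its edges can be partitioned into at most $D+o(D)$ matchings, where the error term depends only on $m$ and $D$.*

We apply it in dual form. Suppose that we have a set of points and a family of subsets, called *lines*, such that:

- two lines share at most one point;
- every point lies on at most $m$ lines;
- every line has at most $D$ points.

Then the points can be partitioned into at most $D+o(D)$ classes, each meeting every line at most once. To see this, add singleton lines until every point lies on exactly $m$ lines, and regard the lines as vertices and the points as edges.

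### 2.1 Description of the Construction

Fix integers $b\ge2$ and $m>2b$, and let $\ell$ be large. In this section, $o(\cdot)$ refers to $\ell\to\infty$ and is uniform over all secrets.

There are $T=(m-2b)\ell$ steps, grouped into *epochs* $g=0,\dots,m-2b-1$ of $\ell$ consecutive steps. Put $D_g=(m-g)\ell$. The gadget has $(m+4b)\ell+1$ parts, of three kinds:

- $m\ell$ *columns*, each containing $m\ell$ vertices, which we call *points*;
- one part containing a *hub* for each step;
- $4b\ell$ *repair parts*, each containing one vertex owned by each pair $(t,c)$.

We maintain a set $F$ of free points and a family of lines contained in $F$. Initially all points are free and the lines are the columns. Each epoch is processed by Procedure 1. All choices are made by a fixed deterministic rule from the information available at the time.

> **Procedure 1: epoch $g$**
>
> 1. Partition $F$ into as few classes as possible, each meeting every line at most once.
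> 2. Select the $b\ell$ classes that miss the fewest lines. Assign them bijectively to the pairs $(t,c)$ of this epoch, as their *cores*.
> 3. For each step $t$ of the epoch, in order, build its $b$ patterns one at a time as follows, and only then read $s_t$.
>    - (a) Start with the core of $(t,c)$ and the hub of step $t$.
>    - (b) For each wrong pattern of an earlier step that is disjoint from this core, *borrow* one vertex from its reserve. The vertex must not have been borrowed before, and must lie in a part not yet used by the new pattern. It now belongs to both patterns.
>    - (c) Add $3b\ell$ vertices owned by $(t,c)$, in repair parts not yet used by the pattern. They form its *reserve*.
> 4. Remove the $\ell$ correct cores from $F$ and from all lines.
> 5. For each wrong core of this epoch, make $D_{g+1}$ of its points into a new line.

Thus every wrong pattern of a finished epoch contains a line. Later cores meet almost all of these lines, and the reserves supply the missing intersections.

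### 2.2 Analysis of the Construction

**Lemma 6.** *For large $\ell$, the following hold in every epoch $g$.*

1. *At the start of the epoch, two lines share at most one point, each point lies on at most $g+1$ lines, and every line has $D_g\pm o(\ell)$ points.*
2. *Items 2 and 5 of the procedure can be carried out. Every line present at the start is missed by $o(\ell)$ cores of the epoch, and every core misses $o(\ell)$ of these lines.*

*Proof.* The first statement holds for $g=0$. We show that it implies the second statement for epoch $g$ and the first for epoch $g+1$. There are fewer than $m$ epochs, so the errors remain $o(\ell)$.

Let $K$ be the number of classes. Proposition 5 gives $K\le D_g+o(\ell)$. The points of a line lie in different classes, so $K\ge D_g-o(\ell)\ge2b\ell$, where we use $D_g\ge(2b+1)\ell$. A line $\Lambda$ is missed by exactly $K-|\Lambda|=o(\ell)$ classes.

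There are at most $bm\ell$ lines. Hence only $o(\ell^2)$ pairs of a class and a line are disjoint. At least $b\ell$ classes are not selected, and each of them misses at least as many lines as any core. So every core misses $o(\ell)$ lines. In particular, a core meets all but $o(\ell)$ columns, and has at least $(m-1)\ell\ge D_{g+1}$ points. This proves the second statement.

In item 4, each old line loses between $\ell-o(\ell)$ and $\ell$ points, so it retains $D_{g+1}\pm o(\ell)$ points. The wrong cores remain in $F$, because the classes are disjoint. The new lines have the required size, are pairwise disjoint, and meet every old line at most once. Each point gains at most one line. ∎

**Lemma 7.** *For large $\ell$, items 3(b) and 3(c) can always be carried out.*

*Proof.* By Lemma 6, a new pattern borrows from $o(\ell)$ patterns of earlier epochs. It borrows from at most $(b-1)\ell$ patterns of its own epoch. So it borrows fewer than $b\ell$ vertices, and at least $3b\ell$ repair parts remain for its reserve.

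A wrong pattern receives at most $b\ell$ requests in its own epoch. By Lemma 6, it receives $o(\ell)$ requests in each later epoch, and thus fewer than $2b\ell$ in total.

Its $3b\ell$ reserve vertices lie in distinct parts. At any request, fewer than $2b\ell$ of them have been borrowed, and fewer than $b\ell$ lie in parts already used by the borrower. One is therefore available. ∎

**Theorem 8.** *Fix $b\ge2$ and $\delta>0$. For every sufficiently large $\kappa$ there is a $(T,b,\kappa)$-gadget with $T\ge(1-\delta)\kappa$.*

*Proof.* We first check the construction. The free points of each column form a line, so a core has at most one point in each column. Hence every pattern has at most one vertex in each part. Property (G1) follows from the order in which the secret is read.

Correct cores of the same epoch are disjoint, and they are removed before the next epoch. Correct patterns have different hubs. A reserve vertex lies in its owner's pattern and in at most one other pattern, and it is borrowed only if the owner's pattern is wrong. This proves (G2).

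Two wrong patterns of the same step share a hub. For wrong patterns of different steps, the later one either meets the earlier one in its core or borrows from it. This proves (G3).

Finally, choose $m>2b$ with $(m-2b)/(m+4b)>1-\delta$. Take $\ell=\lfloor(\kappa-1)/(m+4b)\rfloor$ and pad to $\kappa$ parts. Then $T/\kappa$ tends to $(m-2b)/(m+4b)$ as $\kappa\to\infty$. ∎

## 3 From Gadgets to Streams

Fix $L\ge1$ and gadgets $\Gamma_0,\dots,\Gamma_L$, where $\Gamma_i$ has parameters $(T_i,b_i,\kappa_i)$ and $\Gamma_L$ is trivial. We call $i$ the *level* of $\Gamma_i$. Define
$$k=\sum_{i=0}^L\kappa_i,\qquad A=\prod_{i=0}^LT_ib_i,\qquad \gamma=\sum_{i=0}^L\frac1{T_i\,b_0b_1\cdots b_{i-1}},$$
where an empty product equals $1$. We will rule out every ratio below $1/\gamma$. Let $\eta\in(0,1/2)$ be a constant, to be chosen at the end of the section.

### 3.1 Description of the Stream

The following lemma is a version of the constructions in [6, 7, 1]. Appendix A contains its proof.

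**Lemma 9.** *Fix a set $\Omega$ of size $Q\ge1$, and put $q=\lceil4Q/\eta\rceil$. For every integer $w\ge1$, let $\Delta=\lfloor e^{w/q^2}\rfloor$. There is a set $X$ of size $(Qw)^{qw}$ and, for each $j\in[\Delta]$, a partition $\Pi_j$ of $X$ and a map $h_j:X\to\Omega$, with these properties.*

1. *The map $h_j$ restricts to a bijection from each member of $\Pi_j$ to $\Omega$.*
2. *For $j\ne j'$, a member of $\Pi_j$ and a member of $\Pi_{j'}$ share at most one element.*
3. *For each $j$, all but $\eta|X|$ elements $x$ are $j$-stable. This means that, for every $j'\ne j$, the map $h_j$ is constant on the member of $\Pi_{j'}$ containing $x$.*

**Phases.** The set of *phases* is $\mathcal P=[T_0]\times\dots\times[T_L]$, ordered lexicographically. A *node* of level $i$ is a prefix $(t_0,\dots,t_i)$ of a phase. A node is *closed at* phase $p$ if all phases extending it come strictly before $p$.

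For $p=(t_0,\dots,t_L)$, the nodes $(t_0,\dots,t_{i-1},t)$ with $t<t_i$ are closed at $p$. No prefix of $p$ is closed at $p$. A closed node stays closed at all later phases.

Let $\Omega$ be the product group with one factor $\mathbb Z_{b_i}$ for each node of level $i$, over all levels. Put $Q=|\Omega|$. Let $\pi_p:\Omega\to\Omega$ set to zero the coordinates of the nodes closed at $p$. Apply Lemma 9 to $\Omega$, with $w\to\infty$.

**Sites and labels.** A *site* is a tuple $z=(z_p)_{p\in\mathcal P}\in X^{\mathcal P}$. Let $N$ be the number of sites. A *$(p,j)$-segment* is a set of $Q$ sites that agree outside coordinate $p$, and whose $p$-th coordinates form a member of $\Pi_j$. For fixed $p$ and $j$, these segments partition the sites.

Choose $J=(j_p)_{p\in\mathcal P}$ uniformly from $[\Delta]^{\mathcal P}$. The *label* of a site is
$$\omega(z)=\sum_{p\in\mathcal P}\pi_p\big(h_{j_p}(z_p)\big)\in\Omega. \tag{1}$$
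We write $\omega(z)[t_0,\dots,t_i]$ for its coordinate at a node. A site $z$ is *stable* if $z_p$ is $j_p$-stable for every $p$. At most $\eta|\mathcal P|N$ sites are unstable.

**Vertices.** An *address* is a tuple $a=((t_0,c_0),\dots,(t_L,c_L))$ with $t_i\in[T_i]$ and $c_i\in\mathbb Z_{b_i}$. Its phase is $(t_0,\dots,t_L)$. There are $A$ addresses. We write $a_{-i}$ for $a$ with the pair $(t_i,c_i)$ omitted.

A *block* is a tuple $(i,a_{-i},r,z)$, where $r\in[b_i]$ and $z$ is a site. Every block has its own copy of the vertex set of $\Gamma_i$. The secret $s$ of this copy is given by
$$s_t=\omega(z)[t_0,\dots,t_{i-1},t]\qquad(t\in[T_i]). \tag{2}$$

The vertex set $V$ is the disjoint union of these copies. It does not depend on $J$. Every site carries the same number $C$ of vertices, and $C$ depends only on the gadgets. Merging corresponding parts of the copies at each level divides $V$ into $k$ parts.

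**Edges.** A *description* consists of an address $a$, say of phase $p$, and a pair $(r_i,z^i)$ for each level $i$. Here $r_i\in[b_i]$, and the sites $z^0,\dots,z^L$ must lie in a common $(p,j)$-segment for some $j$.

The associated *candidate edge* is the union, over all levels $i$, of the pattern with step $t_i$ and option $c_i$ in the block $(i,a_{-i},r_i,z^i)$. It has one vertex in each of the $k$ parts. Since $L\ge1$, the blocks met by an edge determine its description.

A description, or its edge, is *flat* if $z^0=\dots=z^L$. Otherwise the index $j$ is unique by Lemma 9(2), and we call it the *direction*. A non-flat edge of phase $p$ is *special* if its direction is $j_p$.

> **Procedure 2: the stream**
>
> 1. Sample $J$.
> 2. Process the phases in increasing order. Within a phase, process its descriptions in a fixed order, independent of $J$.
>    - Present each flat edge.
>    - Present each non-flat edge with probability $1-\eta$, using an independent coin.

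Let $G$ be the hypergraph of presented edges.

### 3.2 Analysis of the Matchings

**Proposition 10.**

1. *The candidate edge associated with a description of phase $p$ depends on $J$ only through $J_{<p}=(j_{p'})_{p'<p}$.*
2. *Let $p=(t_0,\dots,t_L)$. For each level $i$ and each $c\in\mathbb Z_{b_i}$, every $(p,j_p)$-segment contains exactly $Q/b_i$ sites with $\omega(z)[t_0,\dots,t_i]=c$.*
3. *If $j\ne j_p$, then $\omega$ is constant on every $(p,j)$-segment containing a stable site.*

*Proof.* By (G1) and (2), the patterns used in phase $p$ depend only on label coordinates closed at $p$. The terms of (1) indexed by $p'\ge p$ vanish at those coordinates. This proves the first statement.

Along a $(p,j)$-segment, only the term of (1) indexed by $p$ can vary. If $j=j_p$, then $h_{j_p}(z_p)$ takes each value of $\Omega$ once. Since $\pi_p$ preserves the coordinate $(t_0,\dots,t_i)$, the second statement follows. If $j\ne j_p$ and the segment contains a stable site, then this term is constant, which gives the third. ∎

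**Lemma 11.** *With probability $1-o(1)$, we have $\nu(G)\ge(1-2\eta)AN$.*

*Proof.* Fix $J$. Consider an address $a$ of phase $p$ and a $(p,j_p)$-segment $\sigma$. For each level $i$, list the pairs $(r,z)\in[b_i]\times\sigma$ satisfying $\omega(z)[t_0,\dots,t_i]=c_i$. By Proposition 10(2), each list has exactly $Q$ entries.

Form $Q$ candidate edges of address $a$: the first uses the first entry of every list, the second uses the second entry, and so on. By (2), all their patterns are correct in their respective blocks. Doing this for all $a$ and $\sigma$ gives $A\cdot(N/Q)\cdot Q=AN$ edges.

We claim that these edges form a matching. Suppose that two of them use the same block $(i,a_{-i},r,z)$. Their addresses then agree outside level $i$.

- If their steps at level $i$ differ, their patterns in this block are disjoint by (G2).
- If their steps agree, then so do their options, since both are correct. The edges thus have the same address. They also come from the same segment, namely the one containing $z$. As each entry of a list is used once, they are the same edge.

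This proves the claim. The matching depends only on $J$, and its edges are presented independently, each with probability at least $1-\eta$. Chebyshev's inequality completes the proof. ∎

**Lemma 12.** *For every $J$, a matching of non-special candidate edges has at most $\gamma AN+\eta|\mathcal P|CN$ edges.*

*Proof.* The unstable sites carry at most $\eta|\mathcal P|CN$ vertices, so at most that many edges of the matching touch them. Discard those edges. The sites of any remaining edge have a common label. This is clear for a flat edge, and follows from Proposition 10(3) otherwise.

Call a block $(i,a_{-i},r,z)$ *live* if
$$c_{i'}=\omega(z)[t_0,\dots,t_{i'}]\qquad\text{for all }i'<i.$$
To specify a live block of level $i$ at a given site, we choose $r$, the steps at all levels other than $i$, and the options at levels greater than $i$. The other options are forced. The number of choices is
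$$b_i\prod_{i'\ne i}T_{i'}\prod_{i'>i}b_{i'}=\frac{A}{T_i\,b_0\cdots b_{i-1}}.$$
Hence there are exactly $\gamma AN$ live blocks.

Now consider a remaining edge, with address $a$ and common label $\omega$. Let $i<L$ be the first level with $c_i\ne\omega[t_0,\dots,t_i]$, and put $i=L$ if there is none. Charge the edge to its block at level $i$. That block is live, because its site has label $\omega$.

If $i<L$, the edge contains a wrong pattern of this block, so any two edges charged to it intersect by (G3). If $i=L$, the block has a single vertex. In either case, the matching charges the block at most once. ∎

### 3.3 Analysis of the Memory

Fix a deterministic one-pass algorithm with $S$ bits of memory, and let $M$ be its output.

**Lemma 13.** *For each phase $p$, the probability that $M\subseteq E(G)$ and $M$ contains at least $\eta N$ special edges of phase $p$ is at most*
$$\frac{S/\Delta+1}{\eta^2N}.$$

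*Proof.* Let $Y_{p,j}$ be the vector of coins for the descriptions of phase $p$ and direction $j$. Write $Y_{\le p}$ and $Y_{>p}$ for all coins up to and after phase $p$. Let $\Phi$ be the memory state at the end of phase $p$, and put $R=(J,Y_{>p})$ and $Y^*=Y_{p,j_p}$.

By Proposition 10(1), $\Phi$ is a function of $(J_{<p},Y_{\le p})$. This pair is independent of $(j_p,J_{>p},Y_{>p})$. Therefore the conditional mutual information satisfies
$$I(Y^*;\Phi\mid R)=\frac1\Delta\sum_{j=1}^{\Delta}I(Y_{p,j};\Phi\mid J_{<p})\le\frac1\Delta\, I(Y_{p,1},\dots,Y_{p,\Delta};\Phi\mid J_{<p})\le\frac S\Delta. \tag{3}$$
The first inequality holds because the vectors $Y_{p,j}$ are independent given $J_{<p}$.

The pair $(R,\Phi)$ determines $M$, and also determines which members of $M$ are special edges of phase $p$. Let $\mathcal E$ be the event that there are at least $\eta N$ such members and that $Y^*$ marks all of them as presented. It suffices to bound the probability of $\mathcal E$.

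Let $\mu$ be the law of $(R,\Phi,Y^*)$. Let $\mu'$ be the law obtained by replacing $Y^*$ with fresh coins. The divergence $\mathrm{KL}(\mu\,\|\,\mu')$ equals the left side of (3). Moreover,
$$\mu'(\mathcal E)\le(1-\eta)^{\eta N}\le2^{-\eta^2N}.$$
We may assume that $\mu(\mathcal E)>0$. Data processing, applied to the indicator of $\mathcal E$, gives
$$\frac S\Delta\ \ge\ \mu(\mathcal E)\log\frac1{\mu'(\mathcal E)}-1\ \ge\ \mu(\mathcal E)\,\eta^2N-1. \qquad ∎$$

**Theorem 14.** *For every fixed $0<\alpha<1/\gamma$ there is $\beta>0$ with the following property. For every large $n$, there is a distribution on streams of $k$-partite $k$-uniform hypergraphs with $n$ vertices on which any randomized one-pass algorithm using at most $n^{1+\beta/\log\log n}$ bits outputs an $\alpha$-approximation with probability $o(1)$.*

*Proof.* The quantities $A$, $C$, $\gamma$ and $|\mathcal P|$ do not depend on $\eta$. We can thus choose $\eta$ so that
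$$\alpha\big(\gamma A+\eta|\mathcal P|(C+1)\big)<(1-2\eta)A. \tag{4}$$

Given $n$, take the largest $w$ with $CN=C(Qw)^{qw|\mathcal P|}\le n$, and add isolated vertices to reach $n$. Increasing $w$ by one multiplies $N$ by $w^{O(1)}$. Consequently
$$w=\Theta\!\left(\frac{\log n}{\log\log n}\right),\qquad N\ge\frac n{\operatorname{polylog}n},\qquad \Delta=n^{\Theta(1/\log\log n)}.$$
For a sufficiently small constant $\beta>0$, the memory bound is therefore $S=o(\Delta N)$.

By conditioning on its random bits, we may assume that the algorithm is deterministic. Apply Lemma 11, and apply Lemma 13 to each of the constantly many phases. With probability $1-o(1)$, both of the following hold:

- $\nu(G)\ge(1-2\eta)AN$;
- if $M$ is a matching of $G$, it contains at most $\eta|\mathcal P|N$ special edges.

In that event, Lemma 12 shows that a valid output has size at most $\big(\gamma A+\eta|\mathcal P|(C+1)\big)N$. By (4), it is not an $\alpha$-approximation. ∎

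## 4 The Approximation Ratio

### 4.1 Description of the Levels

Fix $\varepsilon\in(0,1)$. Put $\delta=\varepsilon/11$ and $b=\lceil\delta^{-2}\rceil$, and let $k$ be large. For $i\ge1$, set
$$T_i=\lceil\delta k\,(2/3)^i\rceil,$$
and let $L\ge1$ be the first index with $T_L=1$.

For $1\le i<L$, let $\Gamma_i$ be the $(T_i,2,T_i)$-gadget of Lemma 4. Let $\Gamma_L$ be trivial. Since $L=O(\log k)$, for large $k$ these levels use
$$\sum_{i=1}^LT_i\le2\delta k+L\le3\delta k$$
parts.

Give the remaining $\kappa_0\ge(1-3\delta)k$ parts to level $0$. By Theorem 8, for large $k$ there is a $(T_0,b,\kappa_0)$-gadget $\Gamma_0$ with
$$T_0\ge(1-\delta)\kappa_0\ge(1-4\delta)k.$$

### 4.2 Analysis for Maximum Cardinality Matching

**Lemma 15.** *These gadgets satisfy $1/\gamma\ge(1-10\delta)k$.*

*Proof.* For $1\le i\le L$ we have $b_0\cdots b_{i-1}=b\,2^{i-1}$. Hence
$$\gamma k\ \le\ \frac1{1-4\delta}+\frac2{b\delta}\sum_{i\ge1}\Big(\frac34\Big)^i\ \le\ \frac1{1-4\delta}+6\delta\ \le\ \frac{1+6\delta}{1-4\delta}\ \le\ \frac1{1-10\delta}. \qquad ∎$$

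*Proof of Theorem 1.* Lemma 15 gives $(1-\varepsilon)k<1/\gamma$. Apply Theorem 14 with $\alpha=(1-\varepsilon)k$. ∎

### 4.3 Analysis for the Extensions

*Proof of Theorem 2.* Cardinality is a linear, monotone and submodular function, so Theorem 1 gives the lower bounds for the matching problems. It also covers guarantees in expectation, since on our distribution any semi-streaming algorithm with valid output satisfies
$$\mathbb E\big[|M|/\nu(G)\big]\le\frac1{(1-\varepsilon)k}+o(1).$$

Each part of a $k$-partite hypergraph defines a partition matroid on the edges. The common independent sets of these $k$ matroids are the matchings, and each independence oracle can be evaluated from the vertices of the queried edges. The matroids have rank at most $n$ and at most $n^k$ elements. Theorem 1 therefore applies to $k$-matroid intersection as well.

For the upper bounds, greedy achieves the ratio $k$ for both unweighted problems. For the others we use the results of Huang and Sellier [8], which extend the local-ratio method of Paz and Schwartzman [12]. They give one-pass algorithms for matchings in $k$-uniform hypergraphs with the following ratios:

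- $k+1+\varepsilon$ for linear objectives;
- $k+2\sqrt{k+1}+2$ for monotone submodular objectives;
- $k+2\sqrt{k+2}+3$, in expectation, for non-monotone submodular objectives.

Their statements allow an additional matroid constraint, which we take to be free. For fixed $k$ and $\varepsilon$, and under our assumption on marginal values, these algorithms store $O(n\log n)$ edges. ∎

## A Constructing the Partitions of Lemma 9

Following [6], we use nearly orthogonal vectors. Identify $\Omega$ with $\mathbb Z_Q$ by an arbitrary bijection.

Choose $u_1,\dots,u_\Delta\in\{0,1\}^{[w]\times[q]}$ independently. Each vector has a single $1$ in each of its $w$ rows, at independent uniform positions. Thus $\langle u_j,u_j\rangle=w$. For $j\ne j'$, the inner product $\langle u_j,u_{j'}\rangle$ is binomial with $w$ trials and mean $w/q$. By Hoeffding's inequality, it exceeds $2w/q$ with probability at most $e^{-2w/q^2}$. There are fewer than $\frac12e^{2w/q^2}$ pairs, so we can fix the vectors with
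$$\langle u_j,u_{j'}\rangle\le2w/q\qquad(j\ne j').$$
Since $q>2$, their supports are distinct.

Let $X=(\mathbb Z_{Qw})^{[w]\times[q]}$. For $x\in X$, regard $\langle x,u_j\rangle$ as a residue in $\{0,\dots,Qw-1\}$, and set
$$h_j(x)=\big\lfloor\langle x,u_j\rangle/w\big\rfloor.$$
Every orbit of the translation $x\mapsto x+u_j$ has length $Qw$. Cut each orbit into $w$ runs of $Q$ consecutive elements. These runs form the partition $\Pi_j$. We check the three properties.

1. We have $h_j(x+u_j)=h_j(x)+1$ modulo $Q$. So $h_j$ takes every value once on each run.

2. Two distinct elements of a run of $\Pi_j$ differ by $\lambda u_j$, where $0<|\lambda|<Q$. This difference has the same support as $u_j$, and therefore determines $j$.

3. Let $j'\ne j$. Moving within a run of $\Pi_{j'}$ shifts $\langle x,u_j\rangle$, modulo $Qw$, by an integer of absolute value at most $2Qw/q\le\eta w/2$. So $x$ is $j$-stable unless $\langle x,u_j\rangle\bmod w$ is among the first $\lfloor\eta w/2\rfloor$ or the last $\lfloor\eta w/2\rfloor$ residues. For uniform $x\in X$ this residue is uniform. Hence at most $\eta|X|$ elements fail to be $j$-stable. ∎
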